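# Blow-up and global regularity for swirl-free Euler flows within a logarithm of $C^{1,1/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite-energy axisymmetric Euler flow without swirl on $\mathbb R^3$ that is smooth away from the origin and blows up in finite time. Its vorticity has modulus of continuity $d^{1/3}(\log\frac1d)^{\gamma}$ for every $\gamma>1/3$. We also prove that no compactly supported swirl-free vorticity with this modulus blows up when $\gamma\le 1/4$.

## 1. Introduction

Consider the unforced incompressible Euler equations on $\mathbb R^3$, with velocity $u$, vorticity $\omega$ and cylindrical coordinates $(r,\vartheta,z)$. Call a divergence-free datum $u_0$ *admissible* if it is axisymmetric without swirl, lies in $L^2\cap C^{1,\alpha}$ for some $\alpha\in(0,1)$, and has compactly supported vorticity. Let $T_*$ be the lifespan of its classical solution.

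### Previous results

Elgindi [E] proved swirl-free blow-up for small $\alpha$; see [EGM] for finite energy. Córdoba, Martínez-Zoroa and Zheng [CMZ] obtained blow-up for small $\alpha$ with velocity smooth away from the origin, and asked whether the threshold $1/3$ can be reached. Every fixed $\alpha<1/3$ was then reached by Shkoller [Sh], Chen [C], and Shao, Wei, Zhang and Zhang [SWZZ]. The data in [SWZZ] are smooth away from the origin.

The best blow-up result known to us in this class is due to Bang and Cheskidov [BC]. They give one admissible datum in $C^\infty(\mathbb R^3\setminus\{0\})\cap\bigcap_{\alpha<1/3}C^{1,\alpha}$ with $T_*<\infty$. On the rings of that datum [BC, Theorem 1.2], the vorticity amplitude is at least
$$r^{1/3}\exp\Big(c\,\frac{\log(1/r)}{\log\log(1/r)}\Big).$$
It therefore misses $C^{1/3}$ by more than any power of $\log(1/r)$.

In the other direction, admissible data are global if $\omega_0/r\in L^{3,1}$ (Danchin [D]), and more generally if $\omega_0/r\in L^{3,\infty}$ (Shao, Wei and Zhang [SWZ]). The latter condition includes $\omega_0\in C^{1/3}$. The recent constructions of blow-up from smooth data [O, Z, ABC] lie outside the swirl-free class and do not bear on its threshold.

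### New results

Put $\ell(d)=\log(10+1/d)$.

**Theorem 1.** *Let $\kappa>4/3$ and $\mu(d)=d^{1/3}\ell(d)^{1/3}(\log\ell(d))^{\kappa}$. There is an admissible $u_0\in C^\infty(\mathbb R^3\setminus\{0\})$ such that*
$$|\omega_0(x)-\omega_0(y)|\le C\mu(|x-y|),\qquad T_*<\infty,\qquad \int_0^{T_*}\|\omega(t)\|_\infty\,dt=\infty .$$
*For each $t<T_*$, the velocity is smooth away from the origin and $\omega(t)$ has modulus of continuity $C(t)\mu$.*

**Theorem 2.** *Let $u_0$ be admissible and suppose that*
$$\|1_{\{r\ge\rho\}}\,\omega_0/r\|_{L^{3,\infty}}\le C\ell(\rho)^{1/4}\qquad\text{for all }\rho>0 .$$
*Then $T_*=\infty$ and $\|\omega(t)\|_\infty\le\exp(Ce^{Ct})$.*

Theorem 2 needs no sign or parity assumption. Since $\omega_0$ vanishes on the axis and $r^{-2/3}$ is locally in $L^{3,\infty}$, it applies whenever $\omega_0$ has modulus $Cd^{1/3}\ell(d)^{1/4}$.

Let $\gamma_*$ be the infimum of those $\gamma$ for which some admissible datum with vorticity modulus $Cd^{1/3}\ell(d)^\gamma$ blows up. The earlier results give only $0\le\gamma_*\le\infty$. Theorems 1 and 2 give
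$$\tfrac14\le\gamma_*\le\tfrac13 .$$
We do not settle the range $1/4<\gamma\le1/3$, and we do not claim a blow-up rate.

### Ideas and credit

This paragraph is only motivation. The vorticity $\Omega\,(r/z)^{1/3}$ is invariant under the strain $r\partial_r-2z\partial_z$. If it occupies $W$ consecutive logarithmic scales, it dilates the axis, in the variable $\log(1/z)$, at a rate proportional to $\Omega$. Thus $\dot W\approx\Omega W$. This dilation weakens the vorticity arriving from near the axis by the factor $W^{-1/3}$, and that vorticity started at $\log(1/r)\approx W$. This explains the exponent $1/3$ of the logarithm. We choose the initial datum by a fixed point argument, so that the arriving vorticity always has the desired amplitude. Theorem 2 rests on a virial identity for the strain.

Driving small scales by the accumulated strain of larger ones is the idea of [CMZ]. Splitting the velocity into a strain and a remainder follows [KS, E]. The profile $(r/z)^{1/3}$ corresponds to the tail of Chen's limiting one-dimensional profile [C]. The seven-dimensional potential below is used in [SWZZ].

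### Standard facts

We use the following; see [Ch, MB, KP].

* **(F1)** Data in $C^{1,\alpha}\cap L^2$ have a unique local solution. It satisfies $\|u(t)\|_{C^{1,\alpha}}\le C\|u_0\|_{C^{1,\alpha}}\exp(C\int_0^t\|\nabla u\|_\infty)$. If $T_*<\infty$, then $\int_0^{T_*}\|\omega\|_\infty\,dt=\infty$.
* **(F2)** Smooth admissible data have global smooth solutions. On bounded time intervals these depend continuously on the data in $H^k$, $k\ge3$.

## 2. Potential estimates

Write $\omega=-rq\,e_\vartheta$. The scalar $q$ is transported by the flow, which preserves volume. Let $\|q\|_*$ be its $L^{3,\infty}(\mathbb R^3)$ quasinorm. For $U\subset\mathbb R^3$,
$$\|q\|_{L^1(U)}\le C\|q\|_*|U|^{2/3},\qquad \|q\|_{L^2(U)}\le C\|q\|_*|U|^{1/6}.\tag{2.1}$$

Regard $q$ as a function on $\mathbb R^4\times\mathbb R$, radial in the first factor, and let $\phi$ be its Newtonian potential. Then
$$u^r=r\phi_z,\qquad u^z=-2\phi-r\phi_r.\tag{2.2}$$
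If $q$ is odd in $z$, then $\phi=z\psi$, where $\psi$ is the Newtonian potential of $q/z$ on $\mathbb R^4\times\mathbb R^3$. We write $X$ for a point of either space lying over $x=(r,z)$.

Let $\nu_5(x,s)$ and $\nu_7(x,s)$ be the integrals of $|q|$ and $|q/z|$ over $B(X,s)$, in dimensions five and seven respectively. Rotating the disc of radius $s$ about $x$ gives a solid $U\subset\mathbb R^3$ with $|U|\le Cs^2(s+r)$. A ball of radius $s$ meets a sphere of radius $r'$ in $\mathbb R^j$ in measure at most $C\min(s,r')^{j-1}$. Hence
$$\nu_5\le \frac{Cs^3}{s+r}\int_U|q|,\qquad \nu_7\le \frac{Cs^5}{(s+r)(s+z)}\int_U|q|.\tag{2.3}$$
For $j=0,1$, and for $j=2$ off the support of $q$,
$$|\nabla^j\phi|\le C\int_0^\infty\nu_5\,s^{-4-j}ds,\qquad |\nabla^j\psi|\le C\int_0^\infty\nu_7\,s^{-6-j}ds.\tag{2.4}$$

Until Section 6, $q$ is odd and we work in the quadrant $r,z>0$, with coordinates
$$\xi=-\log z,\qquad \theta=\log(r/z),\qquad \eta=-\tfrac13\log(r^2z)=\xi-\tfrac23\theta .$$
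Along trajectories, (2.2) gives
$$\frac{d\xi}{dt}=2\psi+r\psi_r,\qquad \frac{d\theta}{dt}=3\psi+r\psi_r+z\psi_z,\qquad \frac{d\eta}{dt}=\tfrac13(r\psi_r-2z\psi_z).\tag{2.5}$$

**Lemma 3.** *Let $q=q_1+q_2$ be bounded and compactly supported in the open quadrant, with*
$$|q_1|\le m\,r^{-3/4}z^{-1/4}1_{\{\theta\le7\}},\qquad \|q_2\|_*\le m .$$
*Then:*

(a) $|x||\nabla\psi(x)|\le Cm\,(|x|/r)^{1/3}\,|x|/z$.

(b) $|\psi(0,z)|\le Cm(1+\log_+(1/z))+C\|q\|_{L^1}$.

(c) *Let $x_0=(0,z_0)$, and suppose $q_2=0$ within distance $z_0/100$ of $x_0$. For $|x-x_0|\le z_0/200$,*
$$z_0|\nabla\psi(x_0)|\le Cm,\qquad z_0|\nabla\psi(x)-\nabla\psi(x_0)|\le Cm(|x-x_0|/z_0)^{1/4}.$$

*Proof.* We have $|q_1/z|\le Cm\,r^{-3/4}|x|^{-5/4}$. Together with (2.1) and (2.3), this bounds the masses of the two parts by
$$\nu_7^{(1)}\le Cm\,s^5\min(1,s/|x|)^{5/4},\qquad \nu_7^{(2)}\le Cm\,s^{19/3}(s+r)^{-1/3}(s+z)^{-1}.$$
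Insert these in (2.4) and split at $s=|x|$ to get (a). For (b), use them for $s\le1$, and use $\nu_7\le Cs^3\|q\|_{L^1}$ for $s\ge1$.

In (c), the potential of $q_2$ has first and second derivatives bounded by $Cm/z_0$ and $Cm/z_0^2$. The potential of $q_1$ has gradient at most $Cm/z_0$. With $d=|x-x_0|$, the mean value theorem for the kernel bounds the increment of that gradient by
$$Cmz_0^{-5/4}\int_0^\infty\min(1,d/s)\,s^{-3/4}ds\le Cmz_0^{-5/4}d^{1/4}.\qquad\square$$

**Lemma 4.** *There is an absolute constant $b>0$ with the following property. Let $q$ be as in Lemma 3, and let $|g_0|\le1\le m$, $W\ge e^{30}$ and $x_0=(0,e^{-\xi_0})$. Suppose*
$$|b\,qe^{-\eta}-g_0|\le\varepsilon_0\,e^{(|\theta|+|\xi-\xi_0|)/12}\quad\text{on }\ \mathcal R=\{|\xi-\xi_0|\le\log W,\ \theta\le\tfrac14\log W\}.$$
*Then $|-2z\psi_z(x_0)-g_0|\le C\varepsilon_0+CmW^{-5/12}$.*

*Proof.* By scaling take $\xi_0=0$. The linear functional $\mathcal B[q]=-2X_0\cdot\nabla\psi(X_0)$ satisfies
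$$|\mathcal B[q]|\le C\int|X_0-Y|^{-6}|q/z|\,dY.$$
This integral converges for $q=e^{\eta+(|\theta|+|\xi|)/12}$. Indeed, $q/z$ is then at most $C|Y|^{-2}\max(|Y|,|Y|^{-1})^{1/12}(|Y|/r)^{3/4}(|Y|/z)^{3/2}$.

The function $f=e^\eta/z$ is homogeneous of degree $-2$. So the potential $\psi_\rho$ of $f1_{\{|Y|<\rho\}}$ satisfies $\psi_\rho(X)=\psi_1(X/\rho)$. If $c_7|X|^{-5}$ is the Newtonian kernel, it follows that
$$\mathcal B[e^\eta]=\lim_{\rho\to\infty}2\rho\,\partial_\rho\psi_\rho(X_0)=2c_7\int_{S^6}f=:b>0 .$$

It remains to estimate $\mathcal B[q-g_0e^\eta/b]$. The region $\mathcal R$ contributes at most $C\varepsilon_0$. Outside $\mathcal R$ we have $|X_0-Y|\ge c\max(1,|Y|)$, and one of the following holds: $|Y|\ge W$, or $|Y|\le2W^{-3/4}$, or $z\le W^{-1/4}r$.

Note that $z^{-1}dY=Cr^2z\,dy$, where $dy$ is three-dimensional volume. By (2.1) for $q_2$, and by direct integration for the other terms, the mass of $(|q|+e^\eta)/z$ on a dyadic shell $|Y|\sim\rho$ is at most $Cm\rho^5$. On the part of the shell where $z\le W^{-1/4}r$, it is at most $Cm\rho^5W^{-5/12}$. Multiply by $\min(1,\rho^{-6})$ and sum over the shells. $\square$

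## 3. Choice of the data

Fix $p\in(1,2]$ with $4p/3\le\kappa$, and a large number $N$. In Sections 3 and 4, the constants $c,C$ are independent of $N$ and of the integer $n\ge2$ introduced below.

Define a new time by
$$\frac{d\tau}{dt}=\Omega(\tau):=(1+\tau)^p,\qquad \tau(0)=0 .$$
Then $\tau=\infty$ corresponds to $t=T:=1/(p-1)$. Set
$$W=Ne^\tau,\quad M=W^{0.34},\quad H=W^{0.37},\quad K=W^{0.6},\quad K_*=W^{0.64},\quad \varepsilon=W^{-0.01}.$$

We label a particle by the initial value $(a,\eta_0)$ of $(\xi,\eta)$. Define
$$g(a,\tau)=\min\{1,\tfrac2N(N+\tau-a)_+\},\qquad F(a,\tau)=\int_0^\tau g(a,s)\,ds,$$
$$A(\tau)=\frac{N\tau}{4(1+\tau)}+(p-1)\log(1+\tau),\qquad R=A^{-1}:[0,\infty)\to[0,\infty).$$
Here $g$ is the desired dilation rate of the axis. At time $\tau$ we will control only the labels $a\ge A(\tau)$, so $R(a)$ is the time at which the label $a$ is abandoned. Directly from the definitions,
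$$\tau-(a-\tfrac N2)_+\le F\le\min\{\tau,(N+\tau-a)_+\},\qquad |\partial_aF|\le1,\qquad \int_0^{N+\tau+1}e^F\,da\le CW,\tag{3.1}$$
$$g=1\ \text{ and }\ e^F\ge e^\tau(1+\tau)^{1-p}\qquad\text{for }A(\tau)\le a\le A(\tau)+N/4.\tag{3.2}$$

The volume element is $3\pi e^{-3\eta_0}da\,d\eta_0$. Hence
$$|q_0|\le e^{\eta_0}Q(a)\quad\Longrightarrow\quad\|q_0\|_*^3\le C\int Q^3\,da.\tag{3.3}$$

**From a profile to a solution.** Fix a probability density $\varphi\in C_c^\infty((0,1)^2)$ and put $\delta(\eta)=e^{-N-\eta}$. Given a bounded, compactly supported $\Theta\ge0$ on $[0,\infty)\times[-\log N,\infty)$, define
$$q_0=e^{\eta_0}\iint\Theta\big(a-\delta(\eta_0)v_1,\ \eta_0+v_2\big)\varphi(v)\,dv,\tag{3.4}$$
and extend it oddly in $z$. This datum is smooth and compactly supported in the open quadrant, and $\delta\le1$ on its support. Its solution is global, and $\psi\ge0$.

We call $(a',\eta')$ a *source* of the label $(a,\eta_0)$ if $0\le a-a'\le\delta(\eta_0)$ and $0\le\eta'-\eta_0\le1$.

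**From the solution to a new profile.** Put $\Psi=\psi/\Omega$, and let dots denote $d/d\tau$. Let $\Xi(a,\tau)$ be the $\xi$-coordinate of the axis particle that starts at $\xi=a$, and let $\lambda=\partial_a\Xi>0$. By (2.5), along that particle,
$$\dot\Xi=2\Psi\ge0,\qquad \partial_\tau\log\lambda=-2z\Psi_z.\tag{3.5}$$
Writing $[\,\cdot\,]_k$ for truncation to $[-k,k]$, define
$$h(a,\tau)=\max_{0\le s\le\tau}\big\{\Xi(a,s)-\tfrac13F(a,s)+H(\tau)-H(s)\big\},$$
$$E(a,\tau)=\Big[\int_0^\tau[\partial_s\log\lambda-g]_{3M(s)}\,ds\Big]_1,\qquad S(a,\eta)=\min\{s\ge0:h(a,s)\ge\eta\}.$$
Whatever the solution does, these functions satisfy
$$h(a,0)=a,\qquad h-H\text{ is nondecreasing in }\tau,\qquad |E|\le1,\qquad |\partial_\tau E|\le3M.\tag{3.6}$$
The new profile is
$$\mathcal T_n\Theta(a,\eta)=b^{-1}\big(\Omega\,g\,e^{(F+E)/3}\big)\big(a,S(a,\eta)\big)\tag{3.7}$$
if $a\ge0$, $\eta\ge a-\log N$ and $S(a,\eta)\le\min(R(a),n)$. It is zero otherwise.

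**Lemma 5.** *The map $\mathcal T_n$ has a fixed point.*

*Proof.* Let $\mathcal C$ consist of the functions $0\le\Theta\le b^{-1}\Omega(n)e^{(n+1)/3}$ supported in $[0,N+n]\times[-\log N,\bar\eta]$. This set is convex, and it is compact and metrizable in the weak $L^2$ topology.

By (3.3) and the formula for the volume element, $\|q_0\|_*+\|q_0\|_{L^1}$ is bounded on $\mathcal C$ independently of $\bar\eta$. Both norms are conserved. Lemma 3(b), (3.5) and Gronwall's inequality therefore bound $h$ on $[0,N+n]\times[0,n]$ independently of $\bar\eta$. For large $\bar\eta$ we get $\mathcal T_n\mathcal C\subset\mathcal C$.

Weak convergence in $\mathcal C$ implies convergence of the data (3.4) in every $C^k$. By (F2), $h$ and $E$ then converge uniformly on compact sets. By (3.6), so does $S$. The last cutoff in (3.7) is the condition $\eta\le h(a,\min(R(a),n))$, whose boundary is a graph. Hence the images converge boundedly and almost everywhere. The Schauder–Tychonoff theorem applies. $\square$

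From now on $\Theta=\mathcal T_n\Theta$, represented pointwise by (3.7).

## 4. Dynamics of the fixed point

Put $\xi_e(\tau)=\Xi(A(\tau),\tau)$ and $\zeta=\xi-\xi_e(\tau)$. Thus $\zeta$ is the logarithmic depth below the outer edge of the controlled part of the axis.

**Proposition 6.** *There is an absolute $c_0>0$ such that, for $N$ large, all $n$, and $0\le\tau\le n-1$, the following hold.*

**(B1)** $|x||\nabla\Psi(x)|\le M(|x|/r)^{1/3}|x|/z$ *in the quadrant.*

**(B2)** *If $x_0=(0,z_0)$ has $\zeta\ge0$ and $|x-x_0|\le z_0/200$, then*
$$z_0|\nabla\Psi(x_0)|\le M,\qquad z_0|\nabla\Psi(x)-\nabla\Psi(x_0)|\le M(|x-x_0|/z_0)^{1/4}.$$

**(B3)** $\Psi(x)\ge c_0K$ *for $|x|\le e^{-\xi_e-K/2}$.*

**(B4)** $|\log\lambda(a,\tau)-F(a,\tau)|\le1$ *for $a\ge A(\tau)$.*

*Proof.* Assume these bounds on $[0,\tau]$. We prove them at time $\tau$ with $M,c_0,1$ replaced by $M/2,\,2c_0,\,1/2$. For $\tau=0$ there is no evolution to estimate, and the argument needs only (B4), which is then trivial. Since the solution is smooth with compactly supported vorticity, the proposition follows by continuity. Each conclusion below also holds at all earlier times.

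**Step 1. Regions that particles can leave but cannot enter.** Integrate (B1) along circles about the origin and along the diagonal $r=z$. For any axis point $x_0=(0,e^{-\xi_0})$ this gives
$$|\Psi(x)-\Psi(x_0)|+|r\Psi_r(x)|\le CM(1+|\xi-\xi_0|+e^\theta).\tag{4.1}$$
Also $|z\Psi_z|\le CM$ when $\theta\ge-8$. By (B4) and (3.2),
$$\dot\xi_e=2\Psi(0,e^{-\xi_e})+A'\lambda(A,\tau),\qquad A'\lambda(A,\tau)\ge cW(1+\tau)^{-3}.\tag{4.2}$$
Now use (2.5), $\Psi\ge0$ and (B3), noting that $MK_*=W^{0.98}$ and $MW^{1/4}=W^{0.59}$. For $N$ large,
$$\dot\zeta\le-W^{0.99}\qquad\text{if }-1\le\zeta\le K_*,\ \ \theta\le\tfrac14\log W\ \ \text{(axis included)},\tag{4.3}$$
$$\dot\theta\ge-CM\qquad\text{if }-8\le\theta\le7,\tag{4.4}$$
$$\dot\theta\ge c_0K\qquad\text{if }\zeta\ge K,\ \ -8\le\theta\le\tfrac14\log W.\tag{4.5}$$
Define
$$Z_1=\{\zeta\ge-1,\ \theta\le6+\zeta/K,\ \theta\le7\},\qquad Z_2=\{\zeta\ge K,\ \theta\le\tfrac14\log W\},\qquad Z=Z_1\cup Z_2 .$$
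Trajectories cross every face of each $Z_i$ strictly outwards. On the sloping face this holds because
$$\tfrac{d}{d\tau}(\theta-\zeta/K)\ge-CM+W^{0.39}-1>0 .$$
On the other faces it follows from (4.3) and (4.5). Hence a particle in $Z_i$ was in $Z_i$ at all earlier times.

Consider a particle in $Z$ at time $\tau$, or an axis particle with $a\ge A(\tau)$. Let $D$ be one of the functions $1,K,K_*$. By (4.3),
$$\{s\le\tau:\zeta\le D\}\text{ is empty or an interval ending at }\tau,\text{ of length at most }CDW^{-0.99}.\tag{4.6}$$
On this interval $W$ changes by at most a bounded factor.

**Step 2. The functions $E$ and $h$.** Let $a\ge A(\tau)$. By (B2) and (B4), neither truncation in $E$ is active. The derivative $\partial_s(\Xi-F/3-H)$ is positive when $\zeta\ge K$, by (B3), and is always at least $-H$. With (4.6) this gives
$$e^{F+E}=\lambda,\qquad 0\le h-(\Xi-F/3)\le CW^{-0.02}.\tag{4.7}$$

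**Step 3. Particles follow the axis.** Call a particle *tracked* at time $\tau$ if it lies in $Z$ and its label satisfies $a\ge A(\tau)$. For such a particle put
$$d_1=\xi-\Xi(a,\cdot),\qquad d_2=\eta-\eta_0-\tfrac13\log\lambda(a,\cdot).$$
Both vanish initially. We claim that
$$|d_1|+|d_2|\le C\varepsilon.\tag{4.8}$$

Let $x_0$ be the axis particle with label $a$. By (2.5) and (3.5),
$$\dot d_1=2(\Psi(x)-\Psi(x_0))+r\Psi_r(x),\qquad 3\dot d_2=r\Psi_r(x)-2\big(z\Psi_z(x)-z_0\Psi_z(x_0)\big).$$
Work for the moment on a time interval where $|d_1|\le\min(1,e^\theta)$. If $\theta\le-8$, then $|x-x_0|\le3e^\theta z_0$, so (B2) applies at $x$. In particular, (4.4) and (4.5) hold for this particle without the restriction $\theta\ge-8$. If $\theta\ge-8$, use (4.1), the bound $|z\Psi_z|\le CM$, and (B2) at $x_0$. In both cases
$$|\dot d_1|\le CMe^\theta,\qquad|\dot d_2|\le CM(e^\theta+e^{\theta/4}).$$

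While $\zeta>K$, (4.5) gives $\frac d{ds}(MK^{-1}e^{\beta\theta})\ge cMe^{\beta\theta}$ for $\beta=1$ and $\beta=1/4$. Hence
$$|d_1|\le CW^{-0.26}e^\theta,\qquad |d_2|\le CW^{-0.26}(e^\theta+e^{\theta/4}),\qquad e^\theta\le W^{1/4}.$$
The remaining time interval has length at most $CW^{-0.39}$, by (4.6). If it is nontrivial, then $\theta\le7$ on it, and $\theta$ can decrease by at most $1$. There we obtain $|d_1|\le CW^{-0.05}e^\theta$ and $|d_2|\le CW^{-0.05}$. Thus $|d_1|\le C\varepsilon\min(1,e^\theta)$ throughout. This removes the temporary assumption and proves (4.8).

By (4.7), (4.8) and (B4),
$$|\tfrac23\theta-(h(a,\tau)-\eta_0)|\le\tfrac13+C\varepsilon .$$
Since $h(a,\tau)\ge a+H(\tau)-H(0)\ge a+11\tau$ and $\theta\le\frac14\log W$, we get
$$\eta_0\ge a+10\tau-\log N,\qquad \delta(\eta_0)\le W^{-10}.\tag{4.9}$$

Let $(a',\eta')$ be a source with $a'\ge A(\tau)$. By (B4), $|\Xi(a',s)-\Xi(a,s)|\le W(\tau)^{-9}$ for $s\le\tau$. Then (B2), (3.5) and (4.7) yield
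$$|\log\lambda(a',\tau)-\log\lambda(a,\tau)|\le\varepsilon,\qquad \big|\theta-\tfrac32(h(a',\tau)-\eta')\big|\le3.\tag{4.10}$$

**Step 4. Untracked particles in $Z$.** *Such a particle has $\zeta\le1$. If it carries $q\neq0$, it also has $\theta\ge-4$.*

If $a<0$, then $q=0$, and $\zeta<0$ by (4.3). Suppose $0\le a<A(\tau)$. Choose a source with $a'\ge0$, and with $\Theta(a',\eta')\ne0$ if $q\neq0$. At time $R(a')<\tau$ the particle is tracked, and Step 3 gives $\zeta\le1$. By (4.6), $\zeta\le1$ persists and $\tau-R(a')\le CW^{-0.99}$. If $q\ne0$, then $\eta'\le h(a',R(a'))$. So (4.10) gives $\theta\ge-3$ at time $R(a')$, and (4.4) gives $\theta\ge-4$ at time $\tau$.

In particular, every particle in $Z$ with $\zeta\ge2$ is tracked. We have $\lambda\le e^{\tau+1}$ on the controlled labels, and $A'\le N$. So (4.8) and (4.9) show that all sources of such a particle satisfy
$$a'-A(\tau)\ge c\zeta e^{-\tau},\qquad R(a')-\tau\ge c\zeta/W.\tag{4.11}$$

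**Step 5. Vorticity intended for later times.** Call a particle *pending* if it has a source with $\Theta(a',\eta')\ne0$ and $S(a',\eta')>\tau$. *Every pending particle is tracked and lies in $Z_1$.*

Indeed, $a\ge a'>A(\tau)$, and $\eta'>h(a',s)$ for all $s\le\tau$. Initially $\zeta\ge0$ and $\theta\le3$. As long as the particle stays in $Z_1$, (4.8) and (4.10) give $\zeta\ge-C\varepsilon$ and $\theta\le3$. It therefore cannot reach the boundary of $Z_1$.

**Step 6. The vorticity of tracked particles.** Write $S'=S(a',\eta')$. By (4.9), the cutoff $\eta'\ge a'-\log N$ in (3.7) is inactive. By (3.4) and (4.8), $b\,\Omega^{-1}qe^{-\eta}$ is $1+O(\varepsilon)$ times an average, over the sources, of
$$J\cdot1_{\{a'\ge0,\ S'\le\min(R(a'),n)\}},\qquad J=\frac{\Omega(S')\,e^{(F+E)(a',S')/3}}{\Omega(\tau)\,\lambda(a,\tau)^{1/3}}\;g(a',S').$$
If $a'<A(\tau)$, the indicator forces $S'<\tau$. Then $J\le C$ by (3.1), (3.6) and (B4).

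If $a'\ge A(\tau)$, then (3.6) and (4.10) give
$$|H(S')-H(\tau)|\le|\eta'-h(a',\tau)|\le|\theta|+2.\tag{4.12}$$
When $S'<\tau$ we also have $-3\le\theta\le\frac14\log W$, so $H(S')\ge H(\tau)/2$. In either case,
$$\Big|\int_\tau^{S'}M\,ds\Big|\le CW^{-0.03}(|\theta|+2).$$
The time derivatives of $\log\Omega$, $F$, $E$ and $g$ are bounded by $CM$ at all times, including times after $\tau$. Hence (4.7) and (4.10) give $J=g(a,\tau)+O(\varepsilon e^{|\theta|/12})$. In particular,
$$q/\Omega\le Ce^{\eta+|\theta|/12}\qquad\text{for tracked particles}.\tag{4.13}$$

We claim the sharper estimate
$$|b\,\Omega^{-1}qe^{-\eta}-g(a,\tau)|\le C\varepsilon e^{|\theta|/12}\quad\text{on }Z\cap\big(\{\zeta\ge2,\ \theta\ge4\}\cup\{\zeta\ge K_*/2\}\big).\tag{4.14}$$
By (4.11), all sources have $a'\ge A(\tau)$, so only the indicator needs checking.

* If $\theta\ge4$, then $S'\le\tau$ by (4.10), and the indicator equals one.
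* If $\zeta\ge K_*/2$ and $|\theta|\le\log W$, then (4.12) gives $S'-\tau\le CW^{-0.37}\log W$. Also $R(a')-\tau\ge cW^{-0.36}$ and $n-\tau\ge1$. Again the indicator equals one.
* If $|\theta|>\log W$, then $\varepsilon e^{|\theta|/12}\ge1$, and the value of the indicator does not matter.

**Step 7. Improvement of (B1) and (B2).** Split $q/\Omega=q_1+q_2$, where $q_1$ is carried by the tracked particles in $Z_1$. By (4.13),
$$q_1\le Cr^{-3/4}z^{-1/4}1_{\{\theta\le7\}}.$$
By Step 5, the particles carrying $q_2$ are not pending. In terms of their labels, therefore,
$$q_2\le Ce^{\eta_0}e^{F(a,\tau)/3}1_{\{0\le a\le N+\tau+1\}}.$$
Volume preservation, (3.1) and (3.3) give $\|q_2\|_*\le CW^{1/3}$. By Step 4, $q_2$ vanishes on $\{\zeta\ge-1,\ \theta<-4\}$. Lemma 3, with $m=CW^{1/3}$, now gives (B1) and (B2) with $CW^{1/3}\le M/2$ in place of $M$.

**Step 8. Improvement of (B3).** Let $U=\{2\le\zeta\le K/2,\ 4\le\theta\le5\}\subset Z_1$. By (B4) and (3.2),
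$$\Xi(A+N/4,\tau)-\xi_e\ge cW/(1+\tau)>K.$$
So the particles in $U$ have labels $a\in[A,A+N/4]$, where $g=1$. By (4.14), $q/\Omega\ge e^\eta/(2b)$ on $U$.

If $|x|\le e^{-\xi_e-K/2}$, then $|X-Y|\le2|Y|$ for $Y$ over $U$. Positivity of $q$ and scale invariance give
$$\Psi(x)\ge\frac{c_7}{64b}\int_U|Y|^{-5}\,\frac{e^\eta}{z}\,dY=c'(K/2-2),$$
with an absolute $c'>0$. Take $c_0=c'/6$.

**Step 9. Improvement of (B4).** Fix $a\ge A(\tau)$. We bound $\int_0^\tau|\partial_s\log\lambda-g|\,ds$. By (4.6) and (B2), the times at which the axis particle has $\zeta\le K_*$ contribute at most $CMW^{-0.35}=C\varepsilon$.

At any other time $s$, the window $\mathcal R$ of Lemma 4, centred at $\xi_0=\Xi(a,s)$, lies in $Z_2\cap\{\zeta\ge K_*/2\}$. Consider a particle in $\mathcal R$ with label $\tilde a$, and put $D=1+|\xi-\xi_0|$. By (4.8), (B4), $F\ge0$ and $|\partial_aF|\le1$,
$$|\tilde a-a|\le CD,\qquad \min(1,|\tilde a-a|)\le CDe^{-F(a,s)}.$$
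Hence $|\tilde a-a|\le CD^2e^{-F(a,s)}$. Moreover $|\partial_ag|\le2/N$, and $g(\tilde a,s)=g(a,s)=0$ if $|\tilde a-a|<a-N-s$. Therefore
$$|g(\tilde a,s)-g(a,s)|\le CD^4e_a(s),\qquad e_a(s):=\frac{e^{-F(a,s)}}{N\,(1+(a-N-s)_+)^2}.$$
Apply Lemma 4, using (4.14) and the splitting of Step 7. This gives
$$|\partial_s\log\lambda-g|\le C\big(\varepsilon(s)+e_a(s)+W(s)^{-1/12}\big).$$
For $v=s-(a-N)_+\ge0$ we have $F(a,s)\ge\min(v^2/N,v/2)$. Thus $\int_0^\infty e_a\,ds\le CN^{-1/2}$. Altogether $|\log\lambda-F|\le CN^{-0.01}\le1/2$. $\square$

## 5. Proof of Theorem 1

Fix $N$ as in Proposition 6. Constants may now depend on $N$ and $p$, but not on $n$.

We have $A'\ge(p-1)/(1+\tau)$. So (4.2), (3.2) and (B4) give $\dot\xi_e\ge ce^\tau(1+\tau)^{-p}$. Hence
$$\xi_e(\tau)\ge ce^\tau(1+\tau)^{-p}-C\qquad(0\le\tau\le n-1).\tag{5.1}$$

**The modulus of continuity.** Suppose $\Theta(a,\eta)\neq0$. Put $S=S(a,\eta)$ and $\Lambda=\eta+2\log N\ge\log N$. Then $S\le n$ and $A(S)\le a\le N+S$. If $S\ge1$, then
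$$\eta\ge h(a,S-1)\ge\xi_e(S-1)-S/3 .$$
In all cases, then, $e^S(1+S)^{-p}\le C\Lambda$. It follows that
$$1+S+a\le C\log\Lambda,\qquad e^S\le C\Lambda(\log\Lambda)^p.$$
By (3.1), $F(a,S)+a\le N+S$. Therefore
$$e^{a/3}\Theta(a,\eta)\le C(1+S)^pe^{S/3}\le C\Lambda^{1/3}(\log\Lambda)^{4p/3}.\tag{5.2}$$

At time zero, $e^\eta=r^{-2/3}e^{a/3}$ and $\log(1/r)=\frac32\eta-\frac12a$. Since $a\le C\log\Lambda$, on the support of $q_0$ we have
$$\Lambda\le C\ell(r),\qquad e^{\eta+a}\le C/r .$$
This support lies in $\{|z|\le1,\ r\le C|z|\}$.

Differentiating the mollifier in (3.4) costs a factor $C$ in $\eta$ and a factor $Ce^\eta$ in $a$. On the support, $|\nabla\eta|\le C/r$ and $|\nabla a|=e^a$. So (5.2) yields
$$|q_0|\le C\mu(r)/r,\qquad|\nabla q_0|\le C\mu(r)/r^2.\tag{5.3}$$
Thus $\omega_0=q_0\,(x_2,-x_1,0)$ satisfies $|\omega_0|\le C\mu(r)$ and $|\nabla\omega_0|\le C\mu(r)/r$.

Take two points at distance $d$. If both have $r\le2d$, use the first bound. Otherwise $r\ge d$ on the segment joining them, and we use the second bound, noting that $\mu(r)/r$ is decreasing. In both cases the increment of $\omega_0$ is at most $C\mu(d)$.

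**Smoothness away from the origin.** Fix $a_0>0$ and let $n\ge R(a_0)+1$. If $a\le a_0$ and $\Theta(a,\eta)\ne0$, then
$$\eta\le h(a,R(a))\le\Xi(a_0,R(a_0))+H(R(a_0)).$$
By (5.3), $\|q_0\|_{L^1}\le C$. Lemma 3(b) and Step 7 then give $\dot\Xi\le CW^{1/3}(1+\Xi)$. So this bound on $\eta$ is uniform in $n$.

Consequently, on $\{|z|\ge e^{-a_0}\}$, the data $q_0^{(n)}$ are supported a fixed distance from the axis and are bounded in every $C^k$. Since $r\le C|z|$ on the supports, a subsequence of $\omega_0^{(n)}$ converges uniformly on $\mathbb R^3$ and in $C^\infty_{\rm loc}(\mathbb R^3\setminus\{0\})$.

The limit $\omega_0$ has compact support and modulus $C\mu$. The limit $q_0$ is smooth away from the origin and satisfies (5.3). The corresponding velocity $u_0$ is admissible, and is smooth away from the origin by elliptic regularity. Moreover $u_0^{(n)}\to u_0$ in $L^2$, with uniform bounds in $C^{1,1/4}$.

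**Blow-up.** Suppose $T_*>T$. Consider the maximal interval $[0,t_n]\subset[0,T]$ on which $\|\nabla u^{(n)}-\nabla u\|_\infty\le1$. On it, (F1) bounds $u^{(n)}$ in $C^{1,1/4}$ uniformly in $n$. The energy estimate gives
$$\|u^{(n)}-u\|_{L^2}\le C\|u^{(n)}_0-u_0\|_{L^2}\to0.$$
By interpolation, $\|\nabla u^{(n)}-\nabla u\|_\infty\to0$ uniformly on $[0,t_n]$. Hence $t_n=T$ for large $n$.

The flows are therefore uniformly bi-Lipschitz on $[0,T]$, and they fix the origin. This gives $\Xi(a,\tau)\le a+C$, so $\xi_e(\tau)\le A(\tau)+C$. That contradicts (5.1) at $\tau=n-1$ for large $n$. Thus $T_*\le T$, and (F1) gives $\int_0^{T_*}\|\omega\|_\infty\,dt=\infty$.

**Regularity before $T_*$.** For $t<T_*$, the flow is a bi-Lipschitz $C^1$ map preserving the axis and the origin. So (5.3) persists, and with it the modulus $\mu$.

Suppose $u$ is bounded in $C^{k,1/4}_{\rm loc}(\mathbb R^3\setminus\{0\})$ on $[0,t]$, with $k\ge1$. Then so are the flow, its inverse, $q$ and $\omega$. Elliptic regularity gives the same bound for $u$ with $k+1$ in place of $k$. Induction completes the proof. $\square$

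## 6. Proof of Theorem 2

We now drop all sign and parity assumptions. Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Take any point of the axis as the origin. Let $\sigma(\rho)$ be the value at that point of the $z$-derivative of the five-dimensional potential of $q\chi(|y|/\rho)$:
$$\sigma(\rho)=c_*\int_{\mathbb R^3}\frac{r^2z}{|y|^5}\,\chi(|y|/\rho)\,q\,dy,$$
where $c_*$ is an absolute constant. Then
$$w(\rho):=-\rho\sigma'(\rho)=\rho^{-2}\int k(y/\rho)\,q\,dy,\qquad k(y)=c_*r^2z|y|^{-4}\chi'(|y|).$$
By (2.1), $|w|\le C\|q\|_*$. Also $|\sigma(\rho)|\le C\|q\|_{L^1}$ for $\rho\ge1$.

**Lemma 7.** *Let $q$ be compactly supported, with $\|q\|_*\le m$ and $|q|\le m/\rho_0$. On the cylinder $\{r\le4\rho,\ |z|\le4\rho\}$ its velocity satisfies:*

(a) $|u^z(y)-u^z(0)+2\sigma(\rho)z|\le Cm\rho$.

(b) $|u^r/r-\sigma(\rho)|\le Cm\big(1+\log_+\frac{\rho}{\max(r,\rho_0)}\big)$.

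(c) $\int_{-4\rho}^{4\rho}|u^r/r-\sigma(\rho)|^2\,dz\le Cm^2\rho$ *for each $r\le4\rho$.*

The absence of a logarithm in (c) is what the proof of the theorem uses.

*Proof.* By scaling take $\rho=m=1$. By (2.1), (2.3) and the bound on $|q|$,
$$\nu_5(y,s)\le Cs^4\min\{1,(s/r)^{1/3},s/\rho_0\}.$$
By (2.4), the potential of $q\chi(|y|/10)$ has bounded second derivatives on the cylinder. So its gradient there is $\sigma(10)e_z+O(1)=\sigma(1)e_z+O(1)$.

The remaining potential $\tilde\phi$ has its source in $|y|\le20$. Hence
$$|\tilde\phi|\le C,\qquad|\nabla\tilde\phi|\le C\int_0^{60}s^{-4}\nu_5(y,s)\,\frac{ds}s .$$
With (2.2), this proves (a) and (b).

For (c), the range $s\le r$ contributes $O(1)$ pointwise. For $r\le s\le60$, Fubini's theorem, (2.3) and (2.1) give
$$\int_{-4}^4\nu_5(y,s)\,dz\le Cs^3\int_{\{r'\le2s,\ |z'|\le64\}}|q|\le Cs^{13/3}.$$
Since also $\nu_5\le Cs^4$, we get $\|s^{-4}\nu_5\|_{L^2(dz)}\le Cs^{1/6}$. Minkowski's inequality proves (c). $\square$

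**Reduction.** Let
$$\mathcal L(t)=2+\sup_{s\le t}\ \sup_{\text{particles}}\log\frac{r(s)}{r(0)}.$$
This function is finite and continuous on $[0,T_*)$, and $\|\omega(t)\|_\infty\le e^{\mathcal L(t)}\|\omega_0\|_\infty$. Fix a large $L$, and consider times at which $\mathcal L\le L$.

We have $|q_0|\le Cr^{\alpha-1}$. Put $\rho_0=e^{-2L/\alpha}$ and split $q=q'+q''$, where $q'$ is carried by the particles with $r(0)\ge\rho_0$. By hypothesis, with $m=CL^{1/4}$,
$$\|q'\|_*+\|q'\|_{L^1}\le m,\qquad|q'|\le m/\rho_0.$$
The other part satisfies
$$|q''|\le Ce^{-L}r(0)^{\alpha/2-1}\le Cr^{\alpha/2-1},\qquad \|q''\|_{L^1}\le C.$$
Its mass $\nu_5$ is thus at most $C\min(s^{4+\alpha/2},s^2)$, so its potential has bounded gradient. By (2.2), the conclusions of Lemma 7 hold for the full velocity, with $\sigma$ and $w$ computed from $q'$ alone.

Fix a particle $x(t)=(r_x(t),z_x(t))$ off the axis, and a time interval $I$ with $|I|\le c_1/m$. Here $c_1\le1$ is a small constant. Use the moving origin $(0,z_x(t))$, and put $\rho_*=\max(\rho_0,\max_Ir_x)$. We claim that
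$$\int_I|\sigma(\rho_*)|\,dt\le CL^{3/4}.\tag{6.1}$$
This is clear if $\rho_*\ge1$, so assume $\rho_*<1$.

**A virial identity.** Let $D=L^{3/4}$ and define
$$G(r,z)=-\int_0^D\Big(1-\frac sD\Big)k(e^sr,e^{-2s}z)\,ds,\qquad k_D(r,z)=\frac1D\int_0^Dk(e^sr,e^{-2s}z)\,ds.$$
Integration by parts gives
$$(r\partial_r-2z\partial_z)G=k-k_D .$$
For fixed $(r,z)$, the integrands vanish unless $e^sr$ or $e^{-2s}|z|$ lies in $[1/\sqrt2,2]$. This set of $s$ has bounded measure. Hence
$$|G|+|rG_r|+(1+|z|)|G_z|\le C,\qquad|k_D|\le C/D .$$
All these functions are supported in
$$U=\{r\le2,\ r^2|z|\le8,\ |z|\le2e^{2D}\},\qquad |U|\le CD.$$

For $\rho_*\le\rho\le1$ put
$$V(\rho,t)=\rho^{-2}\int G(y/\rho)\,q'\,dy .$$
By (2.1), $|V|\le CmD^{2/3}$. Since $q'$ is transported,
$$\partial_tV=\int_U\rho\,q'(\rho y)\;v(y)\cdot\nabla G(y)\,dy,\qquad v(y)=\rho^{-1}\big(u(\rho y)-u^z(x)e_z\big).$$

Divide $U$ into $U_0=U\cap\{|y|\le2\}$ and the pieces $U_j=U\cap\{2^j<|y|\le2^{j+1}\}$, $1\le j\le CD$. Each $U_j$ lies in the cylinder $\{r\le C2^{-j/2},\ |z|\le2^{j+1}\}$, whose volume is bounded.

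Apply Lemma 7(a) and (c) at scale $2^j\rho$. Part (a) also applies at the particle $x$, because $r_x\le\rho$ and its relative height is zero. We obtain
$$\|v\cdot\nabla G-\sigma(2^j\rho)(k-k_D)\|_{L^2(U_j)}\le Cm .$$
We may replace $\sigma(2^j\rho)$ by $\sigma(\rho)$ here. Indeed, their difference is at most $Cmj$, while $k=0$ and $|k_D|\le C/D$ on $U_j$ for $j\ge1$. Summing over $j$,
$$\|v\cdot\nabla G-\sigma(\rho)(k-k_D)\|_{L^2(U)}\le CmD^{1/2}.$$
The function $\rho q'(\rho\,\cdot)$ has the same $L^{3,\infty}$ norm as $q'$. The two inequalities (2.1) therefore give
$$|\partial_tV-\sigma w|\le CmD^{-1/3}|\sigma|+Cm^2D^{2/3}.\tag{6.2}$$

Now
$$\sigma(\rho)^2=\sigma(1)^2+2\int_\rho^1\sigma w\,\frac{d\rho'}{\rho'},\qquad \log(1/\rho_*)\le CL.$$
Put $\mathcal X^2=\sup_{\rho_*\le\rho\le1}\int_I\sigma(\rho)^2\,dt$. Integrate (6.2) in $t$ and in $\log\rho$, and use $|I|\le1/m$. This gives
$$\mathcal X^2\le CL\big(mD^{2/3}+m^{1/2}D^{-1/3}\mathcal X\big)=C\big(mL^{3/2}+m^{1/2}L^{3/4}\mathcal X\big).$$
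Thus $\mathcal X\le Cm^{1/2}L^{3/4}$, and the Cauchy–Schwarz inequality proves (6.1).

**Conclusion.** Let $\Delta$ be the oscillation of $\log r_x$ on $I$. Since $\frac d{dt}\log r_x=u^r/r$, Lemma 7(b) at scale $\rho_*$ and (6.1) give
$$\Delta\le CL^{3/4}+Cc_1(1+\Delta).$$
For small $c_1$ it follows that $\Delta\le CL^{3/4}$.

So, as long as $\mathcal L\le L$, the function $\mathcal L$ increases by at most $CL^{3/4}$ in each time interval of length $cL^{-1/4}$. For all large $L$, passing from $L/2$ to $L$ therefore takes at least a fixed positive time. Hence $\mathcal L(t)\le Ce^{Ct}$ on $[0,T_*)$. This gives the stated bound on $\omega$, and (F1) gives $T_*=\infty$. $\square$
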